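# $t$-structures that perfect complexes cannot see

Claude

*Autonomous unpublished manuscript*

*The telescope conjecture fails on every smooth projective variety of dimension at least four*

## Introduction

This paper is about the classification of $t$-structures on a stable $\infty$-category. Loregian's thesis [Lor20] collects them into a poset with a $\mathbb Z$-action, finds semiorthogonal decompositions and recollements among the fixed points (Ch. 4 and 5), and proposes the study of this poset as a step towards a classification (§6.2).

For a compactly generated category, the successful classifications concern the *continuous* $t$-structures, those whose truncations commute with filtered colimits. Every $t$-structure generated by compact objects is continuous. The *telescope problem* asks for the converse, which reduces the classification to a question about compact objects. For $t$-structures fixed by the shift it is the *telescope conjecture*: the left class of every recollement is generated by compact objects.

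The answer is positive for every noetherian affine scheme. We show that projective varieties behave in the opposite way. Write $\mathbf D(X)$ for the derived $\infty$-category of quasi-coherent sheaves on $X$.

> **Theorem A.** Let $X$ be any smooth projective variety of dimension $\geq 4$ over an algebraically closed field. Then $\mathbf D(X)$ has
>
> (i) a recollement whose left class is not generated by perfect complexes;
>
> (ii) a continuous $t$-structure, at finite distance from the standard one, which is not compactly generated.

So the telescope conjecture fails for $\mathbb P^4$ and for every abelian, Calabi–Yau or Fano fourfold. By (ii), the failure persists among non-degenerate $t$-structures. We also find the first dimension in which it can occur.

> **Theorem B.** Statements (i) and (ii) also hold for some smooth projective surface, for some smooth projective threefold, and for the derived category of a finite-dimensional algebra of global dimension $2$. On a smooth projective curve, every continuous $t$-structure is compactly generated.

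### Structure of the paper

Section **1** fixes the language and treats curves.

The counterexamples rest on one observation, developed in §**2**. If an operator $x$ is conjugate to its square, then $x^2=0$ implies $x=0$. The *closed* condition $x=0$ is therefore stable under extensions, whereas orthogonality to a compact object is an *open* condition. We encode such an operator in the representations of a finite-dimensional algebra $A$.

In general $\mathbf D(A)$ does not embed in $\mathbf D(X)$. In §**3** we give conditions on a finite family of objects under which the heart they generate *retracts* onto the category of $A$-modules. In §**4** we show that this is enough to build both $t$-structures. In §**5** we find such a family on every $X$ of dimension $\geq4$. It consists of $\mathcal O_X[1]$ and line bundles on fourteen surfaces and nineteen curves.

### A word on the state of the art

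The conjecture comes from stable homotopy theory (see [Wol15] for its history), where it was disproved in [BHLS23]. It holds for commutative noetherian rings [Nee92], for hereditary rings [KŠ10] and for $\mathbb P^1$ [KS19]. The version for all continuous $t$-structures is proved in [HN21] for commutative noetherian rings and in [AH21] for hereditary rings. Thus global dimension $2$ is optimal in Theorem B.

On a noetherian scheme the conjecture holds for recollements whose left class is a *tensor ideal* [BF11]. Theorem A shows that this restriction cannot be dropped on any smooth projective variety of dimension $\geq 4$.

The classical algebraic counterexamples, due to Keller [Kel94] and to Bazzoni and Šťovíček [BŠ17], are non-noetherian rings. We know of no earlier counterexample among finite-dimensional algebras or projective varieties.

Several ideas below are borrowed.

- The use of an idempotent ideal together with Nakayama's lemma is Keller's. The relation $gx=x^2g$, which makes his mechanism finitely presented, is that of the Baumslag–Solitar group.
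- Encoding equations by incidences goes back to von Staudt. Recovering finitely presented algebras from finite-dimensional ones by inverting maps is the theme of [NRS04].
- Transplanting pathologies into geometry, if necessary only up to a retraction, is the strategy of [Vak06, Jel20].
- The objects $J_\nu$ of **3.7** are of the kind constructed by Rickard [Ric02].

### A word on what is left open

We do not decide the conjecture for every surface or threefold. In particular $\mathbb P^2$ and $\mathbb P^3$ remain open. Remark **5.4** indicates where dimension four is used.

### Notation and conventions

The field $k$ is algebraically closed, of any characteristic, and varieties are connected. Stable $\infty$-categories and exact functors are $k$-linear, and we pass to DG models when convenient. We write $\operatorname{Hom}$ for morphisms in the homotopy category, $\operatorname{Ext}^i(Y,Z)=\operatorname{Hom}(Y,Z[i])$, and $\operatorname{RHom}$ for the mapping complex.

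A $t$-structure is a pair $(\mathbf U,\mathbf V)$ with $\operatorname{Hom}(\mathbf U,\mathbf V)=0$, consisting of a *left class* and a *right class*. Unlike [Lor20], we index cohomologically. Modules are left modules unless otherwise stated, and paths compose like functions.

## 1. Continuous $t$-structures.

**Definition 1.1.** Let $\mathbf T$ be a compactly generated stable $\infty$-category. A $t$-structure $(\mathbf U,\mathbf V)$ on $\mathbf T$ is

- *continuous* (or homotopically smashing) if $\mathbf V$ is closed under filtered colimits;
- *compactly generated* if $\mathbf V$ contains every $Z$ such that $\operatorname{Hom}(C,Z)=0$ for all compact objects $C$ of $\mathbf T$ lying in $\mathbf U$;
- *at finite distance* from a given $t$-structure $(\mathbf T^{\le0},\mathbf T^{\ge1})$ if $\mathbf T^{\ge b}\subseteq\mathbf V\subseteq\mathbf T^{\ge a}$ for some integers $a,b$.

We identify a recollement with its stable TTF triple $(\mathbf X,\mathbf Y,\mathbf Z)$ [Lor20, Def. 5.2.15] and call $\mathbf X$ its left class.

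**Lemma 1.2. (Recognition of right classes):** *Let $\mathbf V\subseteq\mathbf T$ be a full subcategory closed under products, filtered colimits, extensions and $[-1]$. Then $\mathbf V$ is the right class of a continuous $t$-structure. If $\mathbf V$ is also closed under $[1]$, it is the middle class of a stable TTF triple.*

*Proof.* The fiber of $Z\to Z'$ is an extension of $Z$ by $Z'[-1]$, so $\mathbf V$ is closed under all limits. A full subcategory of a presentable $\infty$-category which is closed under limits and filtered colimits is presentable and reflective [RS22]. A reflective subcategory of a stable $\infty$-category which is closed under extensions is the right class of a $t$-structure [Lur17, Prop. 1.2.1.16].

In the last case $\mathbf V$ is closed under all colimits. It is then also coreflective, by the adjoint functor theorem. $\square$

**Remark 1.3.** We use the following fact [AGH19, Prop. 2.13]. A bounded $t$-structure on a small stable $\infty$-category $\mathbf C$ induces a continuous $t$-structure on $\mathbf T=\operatorname{Ind}\mathbf C$. It satisfies $\mathbf T^{\le0}=\operatorname{Ind}(\mathbf C^{\le0})$ and $\mathbf T^{\ge0}=\operatorname{Ind}(\mathbf C^{\ge0})$, and its heart is $\operatorname{Ind}(\mathbf C^\heartsuit)$. For a smooth projective variety, or a finite-dimensional algebra of finite global dimension, the standard $t$-structure arises in this way.

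The next statement is a variant of the hereditary results of [KŠ10, KS19, AH21]. We include it to delimit the counterexamples.

**Proposition 1.4.** *If $X$ is a smooth projective curve, every continuous $t$-structure $(\mathbf U,\mathbf V)$ on $\mathbf D(X)$ is compactly generated.*

*Proof.* Quasi-coherent sheaves on $X$ form a hereditary category, so each complex is the sum of its shifted cohomology sheaves. Hence $\mathbf U$ is generated by the shifted sheaves it contains.

Let $f\colon E\to F$ be a map of sheaves with $E[n],F[n]\in\mathbf U$. Then $(\ker f)[n+1]$ is a summand of the cofiber of $f[n]$, so it lies in $\mathbf U$. The object $(\operatorname{im}f)[n]$ is an extension of $(\ker f)[n+1]$ by $E[n]$, so it lies in $\mathbf U$ too.

Now write $F$ as the filtered union of its coherent subsheaves $F_i$, and put $E_i=H^{-n}(\tau_{\mathbf U}(F_i[n]))$. Then $E_i[n]\in\mathbf U$, and $\varinjlim E_i=F$ by continuity. The image $F_i'$ of $E_i\to F$ is contained in $F_i$. So $F[n]$ is the filtered colimit of the compact objects $F'_i[n]\in\mathbf U$. $\square$

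## 2. An operator conjugate to its square.

> So, naturalists observe, a flea
> Has smaller fleas that on him prey.
>
> J. Swift

### 2.1 A ring and two of its fibers.

Let $O=k[x^a\mid a\in\mathbb Z[\tfrac12],\ a\ge0]$, and let $\sigma$ be the automorphism $x^a\mapsto x^{2a}$. Form the skew Laurent ring
$$R=O[g^{\pm1};\sigma],\qquad gf=\sigma(f)g .$$
In particular $gx=x^2g$. The ring $R$ has a *special fiber* $\epsilon\colon R\to k$, given by $g\mapsto1$ and $x^a\mapsto0$ for $a>0$. It has a *generic fiber* $R\hookrightarrow Q$, where $Q$ is the skew field of fractions of the noetherian domain $\operatorname{Frac}(O)[g^{\pm1};\sigma]$.

**Lemma 2.1. (Semicontinuity):** *Let $F$ be a complex of finitely generated free right $R$-modules. If $H^0(F\otimes_Rk)=0$, then $H^0(F\otimes_RQ)=0$.*

*Proof.* We first show that an $r\times r$ matrix $M$ over $R$ with $\epsilon(M)$ invertible is invertible over $Q$.

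Let $\mathfrak m\subset O$ be spanned by the $x^a$ with $a>0$. Then $R\mathfrak m=\bigoplus_jg^j\mathfrak m$ is a two-sided ideal with quotient $k[g^{\pm1}]$. The reduction $\overline M$ has nonzero determinant, so it is injective on $k[g^{\pm1}]^r$.

Suppose $Mv=0$ with $0\ne v\in R^r$. Write $v=\sum_jg^jv_j$ with $v_j\in O^r$, and let $a$ be the least exponent of $x$ occurring in the $v_j$. Then $v=v'x^a$, with $v'$ nonzero modulo $R\mathfrak m$. Since $R$ is a domain, $Mv'=0$. This contradicts the injectivity of $\overline M$. So $M$ is injective on $R^r$. Clearing denominators on the right, it is injective on $Q^r$, hence invertible.

Applying this to square submatrices gives $\operatorname{rk}_QM\ge\operatorname{rk}_k\epsilon(M)$ for every matrix $M$ over $R$. Over $k$, the ranks of the two differentials adjacent to $F^0$ add up to the rank of $F^0$. Over $Q$ they therefore add up to at least that much. $\square$

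### 2.2 Incidence structures.

**Definition 2.2.** An *incidence structure* $\Gamma$ consists of a finite set of *points* $p$ and a finite set of nonempty sets $\ell$ of points, called *lines*. Its quiver has a vertex $0$, a vertex for each point and for each line, and arrows
$$0\xrightarrow{\;a_p\;}p,\qquad p\xrightarrow{\;b_{\ell p}\;}\ell\quad(p\in\ell).$$
The algebra $A_\Gamma$ is the path algebra modulo the relations
$$\sum_{p\in\ell}b_{\ell p}\,a_p=0,\qquad\text{one for each line }\ell. \tag{2.1}$$
It is finite-dimensional. Its global dimension is $2$ as soon as there is a line. We write $e_\nu$ for the idempotent at a vertex $\nu$, and $V_\nu=e_\nu V$ for a module $V$.

**Definition 2.3. (The structure $\Gamma_0$):** There are three *base points* $1,2,3$, and eleven further points, each with a *type*:

| type | points |
|---|---|
| $(1,2)$ | $u_1,\ u_x,\ u_g$ |
| $(2,3)$ | $v_1,\ v_x,\ v_g,\ v_{xx}$ |
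| $(1,3)$ | $w_x,\ w_g,\ w_{xx},\ w_{gx}$ |

There are eleven lines of the *first kind*, namely $\{i,j,p\}$ for each point $p$ of type $(i,j)$. There are eight lines of the *second kind*:
$$\begin{array}{llll}
\{u_x,v_1,w_x\}, & \{u_g,v_1,w_g\}, & \{u_x,v_x,w_{xx}\}, & \{u_x,v_g,w_{gx}\},\\
\{u_1,v_x,w_x\}, & \{u_1,v_g,w_g\}, & \{u_1,v_{xx},w_{xx}\}, & \{u_g,v_{xx},w_{gx}\}.
\end{array} \tag{2.2}$$

An $A_{\Gamma_0}$-module $V$, of any dimension, is *framed* if the following maps are invertible:

- $(a_1,a_2,a_3)\colon V_0\to V_1\oplus V_2\oplus V_3$;
- $b_{\ell p}$ and $b_{\ell j}$, for each line $\ell=\{i,j,p\}$ of the first kind, where $i<j$;
- $b_{\ell i}$, for the three such lines with $p\in\{u_1,v_1,u_g\}$;
- $b_{\ell w}$, for each line $\ell=\{u,v,w\}$ of the second kind.

**Lemma 2.4.** *For a framed module $V$ there are an endomorphism $x$ and an automorphism $g$ of $V_1$, natural in $V$, such that $gx=x^2g$.*

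*Proof.* For $p$ of type $(i,j)$ and $\ell=\{i,j,p\}$, put
$$f(p)=-b_{\ell j}^{-1}b_{\ell i}\colon V_i\to V_j.$$
By (2.1), $a_p$ is $a_j-f(p)a_i$ followed by an isomorphism. For a line $\{u,v,w\}$ of the second kind, (2.1) therefore gives
$$a_3-f(w)a_1=\lambda\,(a_2-f(u)a_1)+\mu\,(a_3-f(v)a_2)$$
for some linear maps $\lambda,\mu$. Since $(a_1,a_2,a_3)$ is invertible, we may compare coefficients. We get $\mu=1$, $\lambda=f(v)$ and
$$f(w)=f(v)f(u).$$

Identify $V_1,V_2,V_3$ through the isomorphisms $f(u_1)$ and $f(v_1)$. Put $x=f(u_x)$ and $g=f(u_g)$; the latter is invertible. The four columns of (2.2) give, in turn,
$$f(v_x)=x,\qquad f(v_g)=g,\qquad f(v_{xx})=x^2,\qquad gx=x^2g.$$
Naturality is clear from the formulas. $\square$

**Corollary 2.5.** *Let $V'\to V\to V''$ be a sequence of framed modules which is exact at $V$. If $x=0$ on $V'$ and on $V''$, then $x=0$ on $V$.*

*Proof.* We have $x^2=0$ on $V_1$, and $x=g^{-1}x^2g$. $\square$

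**Example 2.6. (The two test modules):** Define an $(A_{\Gamma_0},R)$-bimodule $V^R$ with $R^3$ at the vertex $0$ and $R$ at every other vertex. The arrows act by left multiplication, as follows.

Let $a_1,a_2,a_3$ be the coordinate projections. For $p$ of type $(i,j)$, let $f(p)\in R$ be the subscript in the name of $p$, and put $a_p=a_j-f(p)a_i$. For lines of the first and second kind, put respectively
$$(b_{\ell i},b_{\ell j},b_{\ell p})=(f(p),-1,1),\qquad (b_{\ell u},b_{\ell v},b_{\ell w})=(f(v),1,-1).$$
The relations (2.1) hold, because $f(w)=f(v)f(u)$ in $R$ for each line in (2.2).

The modules
$$V^{\rm sp}=V^R\otimes_Rk,\qquad V^{\rm gen}=V^R\otimes_RQ$$
are framed. The operator $x$ is zero on $V^{\rm sp}$ and nonzero on $V^{\rm gen}$.

## 3. Hearts and retractions.

> Le cœur a ses raisons que la raison ne connaît point.
>
> B. Pascal

In this section $\Gamma$ is any incidence structure and $A=A_\Gamma$. We fix a small stable $\infty$-category $\mathbf C$ with finite-dimensional $\operatorname{Hom}$ spaces.

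**Definition 3.1. (Configuration):** A *$\Gamma$-configuration* in $\mathbf C$ is a family of objects $S_\nu$, one for each vertex of the quiver of $\Gamma$, satisfying the following conditions.

- (C1) $\operatorname{Ext}^{<0}(S_\nu,S_{\nu'})=0$. The space $\operatorname{Hom}(S_\nu,S_{\nu'})$ is $k$ if $\nu=\nu'$ and zero otherwise.
- (C2) For $\nu\ne\nu'$, the space $\operatorname{Ext}^1(S_\nu,S_{\nu'})$ is one-dimensional if there is an arrow $\nu\to\nu'$, and zero otherwise. We denote generators by $\alpha_p$ and $\beta_{\ell p}$.
- (C3) For each line $\ell$, the classes $\beta_{\ell p}\alpha_p\in\operatorname{Ext}^2(S_0,S_\ell)$, for $p\in\ell$, are nonzero and proportional.
- (C4) For each point $p$, composition with $\alpha_p$ is an injection $\operatorname{Ext}^1(S_0,S_0)\to\operatorname{Ext}^2(S_0,S_p)$.

We always rescale the $\beta_{\ell p}$ so that the classes in (C3) are equal.

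**Example 3.2.** The simple modules form a $\Gamma$-configuration in $\mathbf D^b(\operatorname{mod}A)$. Condition (C3) is read off from the resolution
$$0\to\bigoplus_\ell Ae_\ell\to\bigoplus_pAe_p\to Ae_0\to S_0\to0,$$
and (C4) is vacuous.

The definition does not ask the $S_\nu$ to be rigid, and it asks for no vanishing in degrees $\geq2$. This freedom is what allows configurations to exist on arbitrary varieties.

Let $\mathbf C'\subseteq\mathbf C$ be the stable subcategory generated by a configuration. By (C1) and [BBD82, 1.3.13–1.3.14], the closure $\mathbf H$ of the $S_\nu$ under extensions is the heart of a bounded $t$-structure on $\mathbf C'$. It is a length category with simple objects $S_\nu$.

**Theorem 3.3. (The retraction theorem):** *There are an object $P\in\mathbf H$ with a right action of $A$, and a $t$-exact functor*
$$G\colon\mathbf C'\to\mathbf D^b(\operatorname{mod}A),$$
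*such that $G(P)\cong A$ as a bimodule.*

We split the proof into four lemmas. By Gabriel's structure theorem [Gab73], $\mathbf H$ is the category of finite-dimensional nilpotent modules over an algebra $\Lambda$ of the following form. It is the completed path algebra of the $\operatorname{Ext}^1$-quiver of $\mathbf H$, modulo a closed ideal contained in the square of the arrow ideal.

By (C2), this quiver is the quiver of $\Gamma$ with finitely many loops added. We normalize $a_p$ and $b_{\ell p}$ to be dual to $\alpha_p$ and $\beta_{\ell p}$. Write $\mathfrak r$ for the radical of $\Lambda$, and $\mathfrak n$ for the closed ideal generated by the loops.

**Lemma 3.4.** *We have $\Lambda/\mathfrak n=A$.*

*Proof.* The algebra $\Lambda/\mathfrak n$ is the path algebra of the quiver of $\Gamma$ modulo certain subspaces $\rho_\ell\subseteq\bigoplus_{p\in\ell}k\,b_{\ell p}a_p$.

Fix $\ell$. For $\lambda\in k^\ell$, let $U_\lambda$ be the representation with $k$ at $0$, at $\ell$ and at each $p\in\ell$, with $a_p=1$ and $b_{\ell p}=\lambda_p$. It is a $\Lambda$-module exactly when $\lambda$ annihilates $\rho_\ell$.

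Let $U\in\mathbf H$ be the extension of $S_0$ by $\bigoplus_{p\in\ell}S_p$ with classes $\alpha_p$. Loops act by zero on one-dimensional spaces, so the modules $U_\lambda$ are precisely the extensions of $U$ by $S_\ell$. Consider the exact sequence
$$\operatorname{Ext}^1(U,S_\ell)\to\bigoplus_{p\in\ell}\operatorname{Ext}^1(S_p,S_\ell)\to\operatorname{Ext}^2(S_0,S_\ell).$$
It shows that $\lambda$ occurs exactly when $\sum\lambda_p\beta_{\ell p}\alpha_p=0$. By (C3), this means $\sum\lambda_p=0$. So $\rho_\ell$ is spanned by the relation (2.1). $\square$

**Lemma 3.5. (Loops move off the source):** *Every $z\in e_p\mathfrak r^me_0$, with $m\geq1$, can be written $z=y\,a_p$ with $y\in e_p\mathfrak r^{m-1}e_p$.*

*Proof.* We claim that $a_p\eta\in e_p\Lambda e_p\,a_p+\mathfrak r^3$ for each loop $\eta$ at $0$.

Suppose not. Choose a linear form $\varphi$ on $e_p\Lambda e_0$ which vanishes on $e_p\Lambda e_p\,a_p+e_p\mathfrak r^3e_0$, and such that the numbers $\xi(\eta)=\varphi(a_p\eta)$ are not all zero. Regard $\varphi$ as an element of the dual of $e_p\Lambda$, on which $\Lambda$ acts by $(z\varphi)(y)=\varphi(yz)$. Let $\varphi_0$ and $\varphi_1$ be the forms taking the coefficient of $a_p$ and of $e_p$, respectively. Then
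$$\eta\varphi=\xi(\eta)\varphi_0,\qquad a_p\varphi_0=\varphi_1,$$
and every other product of an arrow with one of $\varphi,\varphi_0,\varphi_1$ is zero.

So these three forms span a uniserial module with composition factors $S_0,S_0,S_p$, from top to bottom. Its two successive extension classes are $\xi\neq0$ and $\alpha_p$. The existence of this module forces $\alpha_p\xi=0$, contrary to (C4). This proves the claim.

Since $a_p\notin\mathfrak r^2$, the claim gives $a_p\eta\equiv y_\eta a_p$ modulo $\mathfrak r^3$, with $y_\eta\in e_p\mathfrak re_p$. A path from $0$ to $p$ consists of loops at $0$, then $a_p$, then loops at $p$. Applying the congruence repeatedly, such a path of length $m$ is congruent modulo $\mathfrak r^{m+1}$ to an element of $e_p\mathfrak r^{m-1}e_p\,a_p$. The lemma follows by successive approximation, since $\Lambda$ is complete. $\square$

**Lemma 3.6.** *The projection $\pi\colon\Lambda\to A$ has an algebra section $s$ with $s(e_\nu)=e_\nu$.*

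*Proof.* Fix $\ell$. By **3.4**, the element $\sum_{p\in\ell}b_{\ell p}a_p$ of $\Lambda$ lies in $\mathfrak n$. So it is a convergent linear combination of paths from $0$ to $\ell$ of length at least $3$.

Each such path visits exactly one point $p$, and $p\in\ell$. Apply **3.5** to its initial part, from $0$ to $p$. We obtain
$$\sum_{p\in\ell}b_{\ell p}a_p=\sum_{p\in\ell}y_{\ell p}\,a_p,\qquad y_{\ell p}\in e_\ell\mathfrak r^2e_p\subseteq\mathfrak n .$$
Put $s(a_p)=a_p$ and $s(b_{\ell p})=b_{\ell p}-y_{\ell p}$. These elements satisfy (2.1), and $\pi s=\mathrm{id}$. $\square$

The next step uses the stable $\infty$-category and not only its homotopy category.

**Lemma 3.7.** *The functor $s^*\colon\mathbf H\to\operatorname{mod}A$ extends to a $t$-exact functor $G\colon\mathbf C'\to\mathbf D^b(\operatorname{mod}A)$.*

*Proof.* Give $\mathbf T'=\operatorname{Ind}\mathbf C'$ the $t$-structure of **1.3**. The functor $Y\mapsto(e_\nu H^0Y)^*$ on $\mathbf T'$ is cohomological and takes sums to products. By Brown representability it is represented by an object $J_\nu$.

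Multiplication by $s(a_p)$ and $s(b_{\ell p})$ gives natural transformations between these functors, hence morphisms $J_p\to J_0$ and $J_\ell\to J_p$. They satisfy the relations of $A^{\rm op}$ in the homotopy category.

Let $\widetilde A$ be the DG algebra obtained from the path algebra by freely adjoining, for each $\ell$, an arrow $0\to\ell$ of degree $-1$ whose differential is the left side of (2.1). The new arrows compose with no other arrow, so $\widetilde A\to A$ is a quasi-isomorphism.

In a DG model of $\mathbf T'$, choose cocycles representing the morphisms above and a nullhomotopy for each relation. These choices define an action of $\widetilde A^{\rm op}$ on $J=\bigoplus_\nu J_\nu$. Put
$$G(Y)=\operatorname{RHom}(Y,J)^*\in\mathbf D(\widetilde A)\simeq\mathbf D(A).$$
By construction $H^iG(Y)\cong s^*H^i(Y)$, naturally in $Y\in\mathbf C'$. $\square$

*Proof of Theorem 3.3.* Take $P=\pi^*A$ and $G$ as in **3.7**. Then $G(P)=s^*\pi^*A=A$. $\square$

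## 4. The invisible $t$-structures.

**Theorem 4.1. (The criterion):** *Let $\mathbf C$ be a small idempotent complete stable $\infty$-category with finite-dimensional $\operatorname{Hom}$ spaces and a bounded $t$-structure. Suppose that $\mathbf C$ contains a $\Gamma_0$-configuration. Then $\mathbf T=\operatorname{Ind}\mathbf C$ has*

1. *a recollement whose left class is not generated by compact objects of $\mathbf T$;*
2. *a continuous $t$-structure, at finite distance from the induced one, which is not compactly generated.*

We first construct the two $t$-structures. We then find one object which lies in neither right class, although it is orthogonal to all compact objects of both left classes.

Put $A=A_{\Gamma_0}$ and keep the notation of §**3**. Choose $d\geq0$ such that all $S_\nu$ lie in $\mathbf T^{\ge-d}\cap\mathbf T^{\le d}$, and put $N=3d+3$. For the subcategory $\mathbf T'=\operatorname{Ind}\mathbf C'$ of $\mathbf T$, with its own $t$-structure, Remark **1.3** gives
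$$\mathbf T'^{\le0}\subseteq\mathbf T^{\le d},\qquad \mathbf T'^{\ge0}\subseteq\mathbf T^{\ge-d}. \tag{4.1}$$

### 4.1 The two right classes.

For $Z\in\mathbf T$, consider the $A$-modules
$$h^i(Z)=\operatorname{Ext}^i(P,Z).$$
The functors $h^i$ are cohomological and preserve products and filtered colimits.

Let $\Theta$ be the finite list of maps required to be invertible in Definition **2.3**. The action of $\theta\in\Theta$ on $h^i(Z)$ is induced by a morphism between finite sums of the objects $Pe_\nu$. Let $K_\theta\in\mathbf C$ be the cofiber of that morphism. There is a long exact sequence
$$\cdots\to\operatorname{Ext}^i(K_\theta,Z)\to\bullet\xrightarrow{\ \theta\text{ on }h^i(Z)\ }\bullet\to\operatorname{Ext}^{i+1}(K_\theta,Z)\to\cdots \tag{4.2}$$

**Definition 4.2.** For $m\in\{0,\infty\}$, let $\mathbf V_m$ consist of the objects $Z\in\mathbf T$ such that

- (a) $\operatorname{Ext}^i(K_\theta,Z)=0$ for all $\theta\in\Theta$ and all $i\le m+1$;
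- (b) $x=0$ on $h^i(Z)$ for all $i\le m$.

By (a) and (4.2), the module $h^i(Z)$ is framed for $i\le m$, so (b) makes sense. Put
$$\mathbf Y=\mathbf V_\infty,\qquad\mathbf V=\mathbf V_0\cap\mathbf T^{\ge-N}.$$

**Proposition 4.3.** *The class $\mathbf Y$ is the middle class of a stable TTF triple. The class $\mathbf V$ is the right class of a continuous $t$-structure, and $\mathbf T^{\ge d+2}\subseteq\mathbf V\subseteq\mathbf T^{\ge-N}$.*

*Proof.* Conditions (a) and (b) are preserved by products, filtered colimits and $[-1]$. For $m=\infty$ they are also preserved by $[1]$. Condition (a) is preserved by extensions, and then so is (b), by Corollary **2.5**. Now apply Lemma **1.2**.

The objects $P$ and $K_\theta$ lie in $\mathbf T^{\le d}$, which gives $\mathbf T^{\ge d+2}\subseteq\mathbf V$. $\square$

### 4.2 What compact objects see.

Let $G^\vee\colon\mathbf D(A)\to\mathbf T'$ be the right adjoint of $\operatorname{Ind}G$. It preserves colimits, since $\operatorname{Ind}G$ preserves compact objects. It is left $t$-exact, since $\operatorname{Ind}G$ is $t$-exact.

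For an $A$-module $V$, put $Z(V)=G^\vee(V)$, regarded as an object of $\mathbf T$. By (4.1) and Theorem **3.3**,
$$Z(V)\in\mathbf T^{\ge-d},\qquad h^0(Z(V))\cong V,\qquad h^i(Z(V))=0\quad(i\neq0).$$
Example **2.6** and (4.2) then show that
$$Z(V^{\rm sp})\in\mathbf Y\cap\mathbf T^{\ge-N},\qquad Z(V^{\rm gen})\notin\mathbf V_0. \tag{4.3}$$

A compact object of $\mathbf T$ need not lie in $\mathbf C'$. The next lemma supplies the finiteness needed to apply semicontinuity to it.

**Lemma 4.4.** *Let $C\in\mathbf C$ satisfy $\operatorname{Hom}(C,Z)=0$ for all $Z\in\mathbf Y\cap\mathbf T^{\ge-N}$. Then $\operatorname{Ext}^i(C,Z(A))$ is finite-dimensional for $i\le2$.*

*Proof.* Let $j\colon\mathbf T\to\mathbf T'$ be right adjoint to the inclusion, and let $LZ$ be the cofiber of $jZ\to Z$. Then $LZ$ is right orthogonal to $\mathbf T'$, so $LZ\in\mathbf Y$.

By (4.1) and adjunction, $j$ sends $\mathbf T^{\ge0}$ into $\mathbf T'^{\ge-d}\subseteq\mathbf T^{\ge-2d}$. Hence $L$ sends $\mathbf T^{\ge0}$ into $\mathbf T^{\ge-2d-1}$.

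Let $C_1=\tau^{\ge-d-2}C$, the truncation being taken in $\mathbf T$. Then $LC_1\in\mathbf Y\cap\mathbf T^{\ge-N}$, so the composite $C\to C_1\to LC_1$ is zero. Therefore $C\to C_1$ factors through $jC_1$. Since $C$ is compact, it factors through an object $C_2\in\mathbf C'$.

For $i\le2$ we have $\operatorname{Ext}^i(\tau^{\le-d-3}C,Z(A))=0$, because $Z(A)\in\mathbf T^{\ge-d}$. So the composite
$$\operatorname{Ext}^i(C_1,Z(A))\to\operatorname{Ext}^i(C_2,Z(A))\to\operatorname{Ext}^i(C,Z(A))$$
is surjective. Its middle term is $\operatorname{Ext}^i_A(GC_2,A)$, which is finite-dimensional. $\square$

**Lemma 4.5.** *Under the same hypothesis, $\operatorname{Hom}(C,Z(V^{\rm gen}))=0$.*

*Proof.* The functor $\operatorname{RHom}(C,G^\vee(-))\colon\mathbf D(A)\to\mathbf D(k)$ is $k$-linear and preserves colimits. So it is $W\otimes^L_A-$, for the complex of right $A$-modules $W=\operatorname{RHom}(C,Z(A))$.

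This complex is bounded below, since $C$ is bounded above and $Z(A)$ is bounded below. By Lemma **4.4**, $\tau^{\le2}W$ has finite-dimensional total cohomology. As $A$ has finite global dimension, $\tau^{\le2}W$ is represented by a bounded complex $W'$ of finitely generated projective modules.

Every $A$-module $V$ has flat dimension at most $2$, so $\tau^{\ge3}W\otimes_A^LV$ lies in degrees $\ge1$. Hence
$$\operatorname{Hom}(C,Z(V))=H^0(W'\otimes_AV).$$

Now $F=W'\otimes_AV^R$ is a complex of finitely generated free right $R$-modules. By (4.3) and the hypothesis on $C$,
$$H^0(F\otimes_Rk)=\operatorname{Hom}(C,Z(V^{\rm sp}))=0.$$
Lemma **2.1** gives $\operatorname{Hom}(C,Z(V^{\rm gen}))=H^0(F\otimes_RQ)=0$. $\square$

*Proof of Theorem 4.1.* Consider the $t$-structures with right classes $\mathbf Y$ and $\mathbf V$, given by **4.3**. Both classes contain $\mathbf Y\cap\mathbf T^{\ge-N}$. So Lemma **4.5** applies to every compact object of either left class.

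If one of these $t$-structures were compactly generated, its right class would contain $Z(V^{\rm gen})$. Both right classes lie in $\mathbf V_0$, so this contradicts (4.3). $\square$

## 5. Configurations on projective varieties.

> Upward, not Northward.
>
> E. A. Abbott, *Flatland*

### 5.1 Dimension four and higher.

**Theorem 5.1.** *Let $X$ be a smooth projective variety of dimension $n\ge4$. Then $\mathbf D^b(\operatorname{coh}X)$ contains a $\Gamma$-configuration, for every incidence structure $\Gamma$.*

Points of $\Gamma$ will become surfaces in $X$, lines will become curves, and incidence will become intersection.

Fix a very ample divisor $H$. We use Bertini's theorem in the following form [KA79]. Let $Y$ be smooth and projective, and let $Z\subset Y$ be a smooth closed subscheme with $2\dim Z<\dim Y$. For $e\gg0$, the hypersurface sections of degree $e$ containing $Z$ have base scheme $Z$, and a general one is smooth.

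**Lemma 5.2. (The surfaces):** *There are smooth connected surfaces $B_p\subset X$, one for each point of $\Gamma$, with pairwise finite intersections, and line bundles $M_p$ on $B_p$, such that*

1. *$H^0(M_p)$ is one-dimensional, spanned by a section $\alpha_p$;*
2. *$\alpha_p\colon H^1(\mathcal O_X)\to H^1(M_p)$ is injective;*
3. *$\operatorname{Ext}^i_X(M_p,\mathcal O_X)=0$ for $i\le2$.*

*Proof.* We construct the surfaces one at a time. Choose a smooth connected curve $\Delta\subset X$ disjoint from the earlier surfaces. A general complete intersection will do, since $n-1\geq3$.

Cut $X$ successively by $n-2$ general hypersurfaces of large degree containing $\Delta$. This gives a smooth connected surface $B=B_p\supset\Delta$. Since $n-2\ge2$, it meets each earlier surface in a finite set.

At each step we cut a smooth variety $Y$ of dimension $\ge3$, and $H^1(\mathcal O_Y(-eH))=0$ for $e\gg0$. So $H^1(\mathcal O_X)\to H^1(\mathcal O_B)$ is injective. At the last step $Y$ is a threefold, and the self-intersection of $\Delta$ in $B$ is
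$$\Delta^2=\deg N_{\Delta/Y}-e\,H\cdot\Delta .$$
We take $e$ large enough to make it negative.

Put $M_p=\mathcal O_B(m\Delta)$. For $j\ge1$ we have $H^0(\mathcal O_\Delta(j\Delta))=0$. Hence $\mathcal O_B\to M_p$ is bijective on $H^0$ and injective on $H^1$. This proves (1) and (2).

By Serre duality, $\operatorname{Ext}^i_X(M_p,\mathcal O_X)$ is dual to $H^{n-i}(B,M_p\otimes\omega_X)$. For $i\le2$ this vanishes by dimension, unless $n=4$ and $i=2$. In that case the $\operatorname{Ext}$ group is $H^0(B,\omega_B\otimes\omega_X^{-1}(-m\Delta))$. It vanishes for $m\gg0$, because the line bundle then has negative $H$-degree. $\square$

**Lemma 5.3. (The curves):** *There are pairwise disjoint smooth connected curves $C_\ell\subset X$, one for each line of $\Gamma$, and line bundles $L_\ell$ on them, such that*

1. *$C_\ell\cap B_p$ is empty if $p\notin\ell$, and is a single reduced point $z_{\ell p}$ if $p\in\ell$;*
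2. *$\alpha_p$ does not vanish at $z_{\ell p}$;*
3. *$H^0(L_\ell)=0$, $\dim H^1(L_\ell)=1$, and $H^0(L_\ell(z_{\ell p}))=0$ for all $p\in\ell$.*

*Proof.* Again we proceed one line at a time. For $p\in\ell$ choose $z_{\ell p}\in B_p$ away from the zeros of $\alpha_p$, from the other surfaces and from the earlier curves.

Let $C_\ell$ be the intersection of $n-1$ general hypersurfaces of large degree through these points. It is smooth and connected. Its tangent line at $z_{\ell p}$ is general, so it is not tangent to $B_p$. Since $n-1\ge3$, the curve has no other point in common with the surfaces or with the earlier curves.

Let $D$ be a general effective divisor on $C_\ell$ whose degree is the genus of $C_\ell$. Then $h^0(D)=1$, $h^1(D)=0$, and $D$ avoids the points $z_{\ell p}$. So $h^0(D-z_{\ell p})=0$, and $h^1(D-z_{\ell p})=0$ by Riemann–Roch. By Serre duality, $L_\ell=\omega_{C_\ell}(-D)$ satisfies (3). $\square$

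*Proof of Theorem 5.1.* Regard $M_p$ and $L_\ell$ as sheaves on $X$, and put
$$S_0=\mathcal O_X[1],\qquad S_p=M_p,\qquad S_\ell=L_\ell .$$
Each has endomorphism ring $k$ and no negative self-extensions. For (C1) and (C2) it remains to compute $\operatorname{Ext}^i$ between distinct objects, for $i\le1$.

*From $S_0$.* We have $\operatorname{Ext}^i(S_0,S_p)=H^{i-1}(M_p)$, which is $k\alpha_p$ for $i=1$ and zero for $i\le0$. Likewise $\operatorname{Ext}^i(S_0,S_\ell)=H^{i-1}(L_\ell)=0$.

*To $S_0$.* We have $\operatorname{Ext}^i(S_p,S_0)=\operatorname{Ext}^{i+1}(M_p,\mathcal O_X)=0$ by **5.2**(3). Also $\operatorname{Ext}^{i+1}(L_\ell,\mathcal O_X)=0$, because $C_\ell$ has codimension at least $3$.

*To $S_p$.* Let $E$ be $L_\ell$, or $M_q$ with $q\ne p$. The support of $E$ meets $B_p$ in a finite set. At each of these points the annihilator of $E$ contains an $M_p$-regular sequence of length $2$. So the sheaves $\mathcal Ext^i(E,M_p)$ vanish for $i\le1$, and so do the global groups.

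*To $S_\ell$.* The objects $S_{\ell'}$ with $\ell'\ne\ell$, and $S_p$ with $p\notin\ell$, have support disjoint from $C_\ell$. Suppose $p\in\ell$. Then $\operatorname{RHom}(M_p,L_\ell)$ is the Koszul cochain complex of the $n-2$ local equations of $B_p$, acting on the discrete valuation ring of $C_\ell$ at $z_{\ell p}$. These equations generate its maximal ideal. After a change of generators, one is a uniformizer and the others are zero. So the cohomology vanishes in degrees $\le0$ and is $k$ in degree $1$.

For (C3), let $p\in\ell$ and $z=z_{\ell p}$. Define $\beta_{\ell p}$ by pulling back the extension
$$0\to L_\ell\to L_\ell(z)\to k(z)\to0$$
along a surjection $M_p\to k(z)$. By **5.3**(2), the class $\beta_{\ell p}\alpha_p$ is the image of a nonzero element under the connecting map $H^0(k(z))\to H^1(L_\ell)$. This map is injective, because $H^0(L_\ell(z))=0$. So all the classes $\beta_{\ell p}\alpha_p$ are nonzero elements of the one-dimensional space $\operatorname{Ext}^2(S_0,S_\ell)=H^1(L_\ell)$.

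Finally, (C4) is **5.2**(2). $\square$

*Proof of Theorem A.* We have $\mathbf D(X)=\operatorname{Ind}\mathbf D^b(\operatorname{coh}X)$. Apply Theorem **5.1** to $\Gamma_0$, and then Theorem **4.1**. $\square$

**Remark 5.4.** The hypothesis $n\ge4$ lets surfaces meet in finite sets and lets curves miss surfaces. It also kills the extensions back to $\mathcal O_X[1]$. These three facts ensure that every path from $0$ to $\ell$ in the $\operatorname{Ext}^1$-quiver visits only a point of $\ell$, which is what Lemma **3.6** needs.

### 5.2 Dimensions two and three.

We use the following theorem of Orlov [Orl15]. Let $A$ be the algebra of an acyclic quiver with relations. Then there are a smooth projective variety $Y$ and a fully faithful exact functor $\mathbf D^b(\operatorname{mod}A)\to\mathbf D^b(\operatorname{coh}Y)$ which sends every module to a vector bundle.

**Lemma 5.5.** *Let $Y$ be smooth and projective of dimension $\ge3$, with a $\Gamma$-configuration consisting of vector bundles. Its restriction to a smooth hypersurface section of sufficiently large degree is a $\Gamma$-configuration.*

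*Proof.* For $e\gg0$, Serre duality and Serre vanishing give
$$H^i(Y,S_\nu^\vee\otimes S_{\nu'}(-eH))=0\qquad(i\le2).$$
So restriction is bijective on $\operatorname{Hom}$ and $\operatorname{Ext}^1$, and injective on $\operatorname{Ext}^2$. It respects composition, so it preserves (C1)–(C4). $\square$

*Proof of Theorem B.* For the algebra $A_{\Gamma_0}$, apply Theorem **4.1** to Example **3.2**.

Orlov's theorem carries that configuration to a configuration of vector bundles on some $Y$. Pulling back to $Y\times\mathbb P^3$, we may assume $\dim Y\ge3$. Repeated use of Lemma **5.5** gives a threefold and a surface with a $\Gamma_0$-configuration, and Theorem **4.1** applies to both.

The statement about curves is Proposition **1.4**. $\square$
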